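\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.8cm]{geometry}
\allowdisplaybreaks
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\eqdefa{\buildrel\hbox{\footnotesize def}\over =}
\newcommand{\TT}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ii}{{\rm i}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
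\newcommand{\cZ}{\mathcal Z}
\newcommand{\ini}{{\rm in}}
\newcommand{\fin}{{\rm f}}
\newcommand{\step}[1]{\smallskip\noindent$\bullet$ {\bf Step #1.}}

\begin{document}

\title[Exact controllability of the semiclassical NLS]{On the global exact controllability in small time of nonlinear Schr\"odinger equations in any dimension, uniformly in the semiclassical limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing nonlinear Schr\"odinger equation on a torus of any dimension can be steered exactly, in any positive time and with finitely many bilinear controls, between any two sufficiently regular WKB states with positive densities of unit mass. The controls are bounded independently of the Planck constant, and the result includes the limit system, namely the compressible Euler equations for potential flows. The control potentials are the lowest Fourier modes and two explicit lacunary series. They can have any prescribed finite regularity, and the result fails for $C^\infty$ potentials. The proof is an iteration in which non-resonant oscillating controls act through the quadratic terms.
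\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the global exact controllability of the nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
\ii\hbar\pa_t\psi=-\frac{\hbar^2}2\Delta\psi+\bigl(F+g(|\psi|^2)\bigr)\psi,\qquad (t,x)\in[0,T]\times\TT^d .
\end{equation}
Here $d\ge1$, the torus $\TT^d=(\R/2\pi\Z)^d$ carries its normalized measure, and $\int_{\TT^d}|\psi|^2\,dx=1$. The real potential $F(t,\cdot)$ is the control, and it must stay in a fixed finite-dimensional space. The nonlinearity satisfies
\begin{equation}\label{hypg}
g\in C^\infty((0,+\infty);\R),\qquad g'>0 .
\end{equation}
The Gross--Pitaevskii equation is the case $g(\rho)=\rho-1$.

Under the Madelung transform $\psi=\sqrt\rho\exp(\ii S/\hbar)$, equation \eqref{nls} becomes
\begin{equation}\label{qhd}
\left\{\begin{array}{l}
\displaystyle \pa_t\rho+\dv(\rho\nabla S)=0,\\
\displaystyle \pa_tS+\frac12|\nabla S|^2+g(\rho)+F=\frac{\hbar^2}2\frac{\Delta\sqrt\rho}{\sqrt\rho}.
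\end{array}\right.
\end{equation}
This system also makes sense for $\hbar=0$. With $u\eqdefa\nabla S$, it is then the compressible Euler system
\begin{equation}\label{euler}
\pa_t\rho+\dv(\rho u)=0,\qquad \pa_tu+u\cdot\nabla u+\nabla g(\rho)=-\nabla F .
\end{equation}
Grenier \cite{Gre} justified the limit $\hbar\to0$ as long as the solution of \eqref{euler} remains smooth.

Coron, Xiang and Zhang \cite{CXZ} considered the cubic equation with $d=1$ and $F(t,\cdot)\in{\rm span}\{\sin x,\cos x\}$. They showed that the first two terms in the expansions in $\hbar$ of the density and of the velocity are approximately controllable in small time, between states with positive densities. They asked whether finite-dimensional distributed controls can also give \emph{exact} controllability, and they pointed out that the moment method meets a loss of derivatives on the quasi-linear limit system \cite[Section 2.3]{CXZ}. When $d\ge2$ there is a more basic obstacle. The eigenspaces of $\Delta$ have unbounded dimensions, so the linearization at the constant state is not even approximately controllable, whatever the finite-dimensional control space.

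We show that exact controllability nevertheless holds, both for the Euler system and for the wave function itself, in every dimension and with a cost independent of $\hbar$. Let
\[
E_j\eqdefa{\rm span}\{\cos(\xi\cdot x),\ \sin(\xi\cdot x);\ \xi\in\Z^d,\ |\xi|_\infty\le j\},
\]
so that $E_1={\rm span}\{1,\sin x,\cos x\}$ when $d=1$.

\begin{theo}\label{main}
Let $d\ge1$ and $s>d/2+1$ be integers. There exist two real functions $Q_0,Q_1\in H^{s+3}(\TT^d)$ and an integer $k$, depending only on $d$ and $s$, such that the control space
\[
E\eqdefa E_1+{\rm span}\{Q_0,Q_1\}
\]
has the following property. Given $g$ satisfying \eqref{hypg}, $T>0$ and $R>0$, there is $C>0$ such that, for every $\hbar\in[0,1]$ and any two pairs $(\rho^\ini,S^\ini)$, $(\rho^\fin,S^\fin)$ satisfying
\[
\rho>0,\qquad \int_{\TT^d}\rho\,dx=1,\qquad \|\log\rho\|_{H^k}+\|S\|_{H^k}\le R,
\]
one can find a control $F\in C^s([0,T];E)$ for which the solution of \eqref{qhd} issued from $(\rho^\ini,S^\ini)$ exists on $[0,T]$ and satisfies
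\begin{gather*}
(\rho,S)(T)=(\rho^\fin,S^\fin),\\
\|F\|_{C^s([0,T];E)}+\sup_{t\in[0,T]}\bigl(\|\log\rho(t)\|_{H^s}+\|S(t)\|_{H^{s+1}}\bigr)\le C .
\end{gather*}
In particular, for $0<\hbar\le1$ this control steers \eqref{nls} exactly from $\sqrt{\rho^\ini}\exp(\ii S^\ini/\hbar)$ to $\sqrt{\rho^\fin}\exp(\ii S^\fin/\hbar)$.
\end{theo}

The functions $Q_0,Q_1$ are defined in \eqref{defQ}. Since $s$ is arbitrary, they can have any finite number of derivatives. They cannot be replaced by $C^\infty$ functions, even if one only wants to reach $C^\infty$ targets.

\begin{prop}\label{negative}
Let $\hbar\in[0,1]$, let $\widetilde E\subset C^\infty(\TT^d)$ be finite-dimensional, and fix a smooth initial state with positive density of unit mass. The states reached at some time by solutions of \eqref{qhd} with positive density and with $F\in L^1_{\rm loc}([0,\infty);\widetilde E)$ form a meagre set, for the $C^\infty$ topology, among the smooth states with positive density of unit mass.
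\end{prop}

\begin{remark}
The states in Theorem \ref{main} may depend on $\hbar$. Hence all WKB states $a^\hbar\exp(\ii S/\hbar)$ are allowed, provided that $S$ and a complex logarithm of $a^\hbar$ are bounded in $H^k$. We do not expand in $\hbar$, and the corrector equations of \cite{CXZ} are neither needed nor studied here. The value of $k$, given in \eqref{exponents}, is much larger than $s$, and we have not tried to lower it. Thus the trajectory is less regular than its end points.
\end{remark}

\begin{remark}
The proof is unchanged if arbitrary real trigonometric polynomials are added to $Q_0$ and $Q_1$. Therefore the admissible pairs are dense in $H^{s+3}\times H^{s+3}$.
\end{remark}

\begin{remark}
Fix $\hbar\in(0,1]$ and let $g(\rho)$ be a positive integer power of $\rho$. Nersesyan \cite[Main Theorem]{Ner1} proved that, for every integer $m>d/2$ and every time, any two nowhere vanishing $H^m$ states of unit mass can be joined approximately in $H^m$ by a control in $L^2(0,T;E_1)$. If this result replaces Theorem \ref{approx} in Section \ref{sec-concl}, one obtains exact controllability, with controls in $L^2(0,T;E)$, between any two nowhere vanishing $H^k$ states of unit mass, whatever their winding numbers. No uniformity in $\hbar$ is claimed in that case.
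\end{remark}

\begin{remark}
Exact bilinear controllability is subject to the compactness obstruction of Ball, Marsden and Slemrod \cite{BMS}, of which Proposition \ref{negative} is a variant. On an interval, local exact results are due to Beauchard \cite{Bea} and to Beauchard and Laurent \cite{BL}. The results closest to ours are those of Nersesyan \cite{Ner2} and of Buffe, Duca and Robert \cite{BDR}. They prove small-time global exact controllability of nonlinear Schr\"odinger equations on the circle with five potentials, two of which have finite regularity. They allow much rougher states than we do, and \cite{Ner2} also allows vacuum. Their proofs rest on the linearized equation and require $d=1$ and a fixed $\hbar$. In higher dimensions, small-time approximate results were obtained in \cite{DN,BP,BCP,Ner1}. We know of no earlier exact result for a nonlinear Schr\"odinger equation with finitely many bilinear controls when $d\ge2$, and of none which is uniform in $\hbar$.

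For the compressible Euler system with a finite-dimensional force, Nersisyan \cite{Nsi} proved approximate controllability on $\TT^3$, and Coron \cite{Cor02} proved a local exact result, in large time, for the one-dimensional water tank. Shirikyan's negative result for the incompressible system \cite{Shi} concerns targets which are only slightly smoother than the force.
\end{remark}

\section{Sketch of the proof}

Throughout the paper $d$, $s$ and $g$ are fixed, and no constant depends on $\hbar\in[0,1]$.

\subsection{The hydrodynamic system around the constant state}
We write $\rho=1+r$ and $X=(r,S)$, so that $r$ has zero mean. We call $X$ a \emph{state} if $1+r>0$. The means of $S$ and $F$ have no influence on $r$ and $\nabla S$. Except at the end of Section \ref{sec-concl}, we therefore discard the mean of the second component of every pair. With $c^2\eqdefa g'(1)$, system \eqref{qhd} reads
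\begin{equation}\label{sys}
\pa_tX=\cG(X)-(0,F),\qquad \cG(X)\eqdefa\cL X+\cB(X),
\end{equation}
where
\begin{align*}
\cL X&\eqdefa\Bigl(-\Delta S,\ -c^2r+\frac{\hbar^2}4\Delta r\Bigr),\\
\cB(X)&\eqdefa\Bigl(-\dv(r\nabla S),\ -\frac12|\nabla S|^2-g(1+r)+c^2r-\frac{\hbar^2}4\frac{r\Delta r}{1+r}-\frac{\hbar^2}8\frac{|\nabla r|^2}{(1+r)^2}\Bigr).
\end{align*}
Let $\cX^m$ be the space defined by the norm
\[
\|X\|_m\eqdefa\|r\|_{H^m}+\hbar\|\nabla r\|_{H^m}+\|\nabla S\|_{H^m}.
\]
All Sobolev indices are integers. If $m>d/2+1$, the map $\cG$ is smooth from the states of $\cX^{m+2}$ into $\cX^m$. Its derivatives are bounded, uniformly in $\hbar$, on sets where $\|X\|_{m+2}$ and $1/\rho$ are bounded.

The system is reversible. If $\overline X\eqdefa(r,-S)$ and if $(X,F)$ solves \eqref{sys}, then so does $(\overline X(T-t),F(T-t))$.

\subsection{Approximate controllability, uniformly in $\hbar$}
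The low modes are used to come close to a given state. The following statement is proved in Section \ref{sec-approx} by the Agrachev--Sarychev method \cite{AS}, along the lines of \cite{Nsi,CXZ,DN}.

\begin{theo}\label{approx}
Let $m>d/2+1$ and $T,R,\e>0$. There exist a finite set $\mathcal U\subset C_c^\infty((0,T);E_1)$ and $C>0$ with the following property. Let $\hbar\in[0,1]$, and let $X^\ini,X^\fin$ be states of norm at most $R$ in $H^{m+8}\times H^{m+8}$, with densities at least $1/R$. Then, for some $F\in\mathcal U$, the solution of \eqref{sys} issued from $X^\ini$ exists on $[0,T]$ and satisfies
\[
\|X(T)-X^\fin\|_m<\e,\qquad \|X(t)\|_m\le C,\qquad \rho\ge1/C .
\]
\end{theo}

\subsection{Exact steering to the constant state}
The core of the paper is the next result, proved in Section \ref{sec-exact}.

\begin{theo}\label{local}
Let $Q_0,Q_1$ and $k$ be given by \eqref{defQ} and \eqref{exponents}. For every $T>0$ there is $\e>0$ with the following property. For every $\hbar\in[0,1]$ there is a smooth state $Y$, of norm at most $1$ in $H^k\times H^k$ and with density at least $1/2$, such that every $X^\ini$ with
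\[
\|X^\ini-Y\|_{k-8}\le\e
\]
is steered to $X(T)=0$ by a control $F=w_0(t)Q_0+w_1(t)Q_1$. The functions $w_0,w_1$ are compactly supported in $(0,T)$ and have norm at most $1$ in $C^s$. The solution satisfies $\|X(t)\|_s\le1$ and $\rho\ge1/2$.
\end{theo}

The mechanism is known in physics as the ponderomotive effect. Consider the potential
\[
a(t)\cos(\Lambda t)\,\theta(x)\cos(jLx_1),
\]
where $L$ is large and $\Lambda$ is close to, but different from, the eigenfrequency of the wave $\cos(jLx_1)$. It forces a standing wave which disappears when $a$ is switched off. In the meantime, through the quadratic terms, this wave acts as a slow potential proportional to $a(t)^2\theta(x)^2$. One function of $x$ can thus store many profiles $\theta_j$ on different carriers $\cos(jLx_1)$, and the time frequency of a scalar control selects one of them. The functions $Q_0,Q_1$ store larger and larger families of profiles, which are used on a sequence of time intervals of finite total length.

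We borrow several general ideas. The use of a non-trivial reference trajectory and of a power series expansion goes back to Coron's return method and to its relatives \cite[Chapters 6 and 8]{Cor}. Oscillating scalar controls were used to recover lost directions at the quadratic order in \cite{BM,BMP}; in \cite{BM} infinitely many directions are recovered, for a specially designed parabolic nonlinearity. Controlling growing ranges of frequencies on shrinking time intervals is the strategy of Lebeau and Robbiano \cite{LR}; see also \cite{Mar}. Here no dissipation is available. Instead, as in a Nash--Moser scheme, we play a rapidly decreasing low norm against a growing high norm.

\subsection{Proof of Theorem \ref{main}}\label{sec-concl}
Apply Theorem \ref{local} with the time $T/4$, which gives $\e$ and $Y$. Next apply Theorem \ref{approx} with the time $T/4$, with $m=k-8$ and with the target $Y$. We obtain a control which steers $X^\ini=(\rho^\ini-1,S^\ini)$ to $0$ in time $T/2$. In the same way we steer $\overline{X^\fin}$ to $0$, and we reverse time. The four pieces vanish near the junction times. Their concatenation is therefore bounded in $C^s([0,T];E)$, and it steers $X^\ini$ to $X^\fin$ with uniform bounds on $\|X(t)\|_s$ and $1/\rho$.

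It remains to adjust the mean of $S$. By \eqref{qhd},
\[
\frac d{dt}\int_{\TT^d} S\,dx=-\int_{\TT^d}\Bigl(\frac12|\nabla S|^2+g(\rho)+F-\frac{\hbar^2}8|\nabla\log\rho|^2\Bigr)dx
\]
is uniformly bounded. Since $1\in E$, we get $S(T)=S^\fin$ by adding to $F$ a uniformly bounded multiple of a fixed function of $C_c^\infty(0,T)$ with integral $1$. \qed

\section{The continuous dependence and regularity of the hydrodynamic system}

We use the complex velocity and the weighted energy of \cite{BDD,BDS}. Set
\[
\ell\eqdefa\log\rho,\qquad z\eqdefa\nabla S-\frac{\ii\hbar}2\nabla\ell,\qquad V\eqdefa(\ell,z),\qquad \mathsf p(\ell)\eqdefa e^\ell g'(e^\ell)>0 .
\]
The vector $V$ is a smooth function of $(r,\hbar\nabla r,\nabla S)$, and conversely. Hence, for $m>d/2+1$, the map $X\mapsto V$ is bi-Lipschitz from $\|\cdot\|_m$ to $\|\cdot\|_{H^m}$, uniformly in $\hbar$, on sets where $\|X\|_m$ and $1/\rho$ are bounded. Since $z$ is a gradient, \eqref{qhd} gives
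\begin{equation}\label{eqV}
\pa_tV=\cA V+G(V)\nabla V-(0,\nabla F),
\end{equation}
where, for $W=(\alpha,\zeta)$ with values in $\R\times\mathbb C^d$ and with $u=\re z$,
\begin{align*}
\cA W&\eqdefa\Bigl(-\dv\re\zeta,\ -c^2\nabla\alpha+\frac{\ii\hbar}2\Delta\zeta\Bigr),\\
G(V)\nabla W&\eqdefa-\bigl(u\cdot\nabla\alpha,\ (z\cdot\nabla)\zeta+(\mathsf p(\ell)-c^2)\nabla\alpha\bigr).
\end{align*}
The function $G$ is smooth, does not depend on $\hbar$, and $G(0)=0$.

We recall the classical local theory. Let $m>d/2+1$, let $X(0)\in\cX^m$ be a state and let $F\in L^1(0,T;H^{m+1})$. There is a unique maximal solution which is continuous with values in the states of $\cX^m$, and it can be continued as long as $\|V\|_{W^{1,\infty}}$ stays bounded. For $\hbar=0$ this is the theory of symmetrizable hyperbolic systems \cite[Chapter 2]{Maj}. For $\hbar>0$ it follows from Duhamel's formula for \eqref{nls} in the algebra $H^{m+1}$ and from Moser's inequalities.

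\begin{lemma}\label{energy}
Let $m>d/2+1$ and let $X$ be a solution with $\|V(t)\|_{H^m}\le R$ on $[0,T]$. If $W\in C([0,T];H^{m+2})$ solves $\pa_tW=\cA W+G(V)\nabla W+h$, then
\[
\|W(t)\|_{H^m}\le C\Bigl(\|W(0)\|_{H^m}+\int_0^t\|h\|_{H^m}\,dt'\Bigr),
\]
where $C$ depends only on $m$, $R$ and an upper bound for $T$. In particular $C$ does not depend on $F$.
\end{lemma}

\begin{proof}
We have
\[
(z\cdot\nabla)\zeta-\frac{\ii\hbar}2\Delta\zeta=(u\cdot\nabla)\zeta-\frac{\ii\hbar}{2\rho}\dv(\rho\nabla\zeta),
\]
and the last operator is skew-symmetric in $L^2(\rho\,dx)$. Using $\pa_t\rho+\dv(\rho u)=0$ and writing $h=(h_1,h_2)$, we find
\[
\frac d{dt}\int\rho\bigl(|\zeta|^2+\mathsf p\alpha^2\bigr)=\int\bigl(2\alpha\nabla(\rho\mathsf p)\cdot\re\zeta-\rho\mathsf p'\alpha^2\dv u\bigr)+2\int\rho\bigl(\mathsf p\alpha h_1+\re(\bar\zeta\cdot h_2)\bigr).
\]
The right-hand side is at most $C(\|V\|_{W^{1,\infty}})\|W\|_{L^2}(\|W\|_{L^2}+\|h\|_{L^2})$. We apply this to $\pa_x^\beta W$ for $|\beta|\le m$. Since $\|[\pa_x^\beta,G(V)]\nabla W\|_{L^2}\le C(R)\|W\|_{H^m}$, Gronwall's lemma gives the result.
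\end{proof}

\begin{theo}\label{stab}
Let $m>d/2+1$ and $R,T_0>0$. There exist $\delta,C>0$ such that the following holds for $T\le T_0$ and for every $F\in C([0,T];H^{m+3})$. Assume that $\widetilde X\in C([0,T];\cX^{m+2})$ satisfies
\[
\pa_t\widetilde X=\cG(\widetilde X)-(0,F)+e,\qquad \|\widetilde X(t)\|_{m+1}\le R,\qquad \widetilde\rho\ge1/R,
\]
and that $X^\ini\in\cX^{m+2}$ satisfies
\[
\e\eqdefa\|X^\ini-\widetilde X(0)\|_m+\int_0^T\|e\|_m\,dt\le\delta .
\]
Then the solution of \eqref{sys} issued from $X^\ini$ exists on $[0,T]$, and $\|X(t)-\widetilde X(t)\|_m\le C\e$.
\end{theo}

\begin{proof}
The vector $\widetilde V$ solves \eqref{eqV} up to a residual $e'$ with $\|e'\|_{H^m}\le C\|e\|_m$. The difference $W=V-\widetilde V$ solves the equation of Lemma \ref{energy} with $h=(G(V)-G(\widetilde V))\nabla\widetilde V-e'$. As long as $\|W\|_{H^m}\le1$, we have $\|h\|_{H^m}\le C(\|W\|_{H^m}+\|e\|_m)$, so that $\|W\|_{H^m}\le C\e$ by Gronwall's lemma. For small $\delta$, the continuation criterion concludes the proof.
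\end{proof}

Our potentials have only $s+3$ derivatives. The next theorem shows that the solution is much more regular once the control is switched off, because the control is smooth in time.

\begin{theo}\label{reg}
For every integer $\nu\ge1$ there exist $\delta,C>0$ with the following property. Let $T\le1$, $\Lambda\ge1$ and $F\in C_c^\infty((0,T);H^{s+3})$. If
\[
\|X^\ini\|_{s+2\nu}\le\delta,\qquad \sup_t\|\pa_t^jF\|_{H^{s+1}}\le\delta\Lambda^{(j-1)_+}\quad(0\le j\le\nu),
\]
then the solution issued from $X^\ini$ exists on $[0,T]$ and $\|X(T)\|_{s+\nu}\le C\Lambda^\nu$.
\end{theo}

\begin{proof}
Existence follows from Theorem \ref{stab} with $\widetilde X=0$. Truncating the Fourier series of $X^\ini$ and $F$ preserves the assumptions, and the corresponding solutions converge in $\cX^s$ by the same theorem. We may thus assume that the solution is $C^\infty$. Put $V_j\eqdefa\pa_t^jV$. Every space-time derivative $W$ of $V$ has the form $(\alpha,\nabla\varphi-\frac{\ii\hbar}2\nabla\alpha)$ with $\alpha,\varphi$ real. Then $\re\cA W=(-\Delta\varphi,-(c^2-\frac{\hbar^2}4\Delta)\nabla\alpha)$, and therefore
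\begin{equation}\label{ell}
\|\nabla W\|_{H^s}\le C\|\cA W\|_{H^s}.
\end{equation}

\step{1} \emph{Time derivatives.} Let $\cN(t)\eqdefa\sum_{j\le\nu}\Lambda^{-(j-1)_+}\|V_j(t)\|_{H^s}$. Since $F$ vanishes near $t=0$, equation \eqref{eqV} gives $\cN(0)\le C\delta$. We argue on an interval where $\cN$ is less than a small fixed constant. There the chain rule gives $\|\pa_t^i(G(V))\|_{H^s}\le C\Lambda^{(i-1)_+}\cN$ for $0\le i\le\nu$. Moreover
\begin{equation}\label{eqVj}
\pa_tV_j=\cA V_j+G(V)\nabla V_j+h_j,\qquad h_j=\sum_{i=1}^j\binom ji\pa_t^i(G(V))\nabla V_{j-i}-(0,\nabla\pa_t^jF).
\end{equation}
For $j\le\nu-1$, \eqref{ell} and \eqref{eqVj} yield
\[
\|\nabla V_j\|_{H^s}\le C\Lambda^j+C\cN\sum_{i=0}^j\Lambda^i\|\nabla V_{j-i}\|_{H^s}.
\]
The term $i=0$ is absorbed by the left-hand side, and by induction $\|\nabla V_j\|_{H^s}\le C\Lambda^j$. Consequently $\|h_j\|_{H^s}\le C\Lambda^{(j-1)_+}(\cN+\delta)$ for all $j\le\nu$. Lemma \ref{energy} now gives $\cN(t)\le C\delta+C\int_0^t\cN$, hence $\cN\le C\delta$. If $\delta$ is small, this bound holds on all of $[0,T]$ by continuity.

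\step{2} \emph{Space derivatives at $t=T$.} We claim that $\|V_j(T)\|_{H^{s+m}}\le C\Lambda^{j+m}$ when $j+m\le\nu$. For $m=0$ this is Step 1. Let $j+m+1\le\nu$. Assume the claim for all orders up to $m$, and for the order $m+1$ and the indices less than $j$. As $F$ vanishes near $T$, for $|\beta|=m$ we have at $t=T$
\[
\cA\pa_x^\beta V_j=\pa_x^\beta V_{j+1}-G(V)\nabla\pa_x^\beta V_j-[\pa_t^j\pa_x^\beta,G(V)]\nabla V .
\]
The commutator is a sum of products of a smooth function of $V$ and of derivatives of $V$ whose orders add up to $j+m+1$. A factor with $m+1$ space derivatives has fewer than $j$ time derivatives, so the induction hypothesis covers every factor. The commutator is thus $O(\Lambda^{j+m+1})$ in $H^s$. We apply \eqref{ell} and absorb the term containing $G(V)$, which proves the claim. The theorem follows from the case $j=0$, $m=\nu$ and from Moser's composition inequality.
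\end{proof}

\begin{proof}[Proof of Proposition \ref{negative}]
Consider the trajectories for which $T$, $\|F\|_{L^1(0,T;\widetilde E)}$ and $\sup_t\|V\|_{W^{1,\infty}}$ are at most $n$. In the proof of Lemma \ref{energy} take $W=V$, and use the tame bound $\|[\pa_x^\beta,G(V)]\nabla V\|_{L^2}\le C(n)\|V\|_{H^m}$. It shows that the end points of these trajectories are bounded in every $H^m$. They form a relatively compact, hence nowhere dense, subset of an infinite-dimensional Fr\'echet space. The reachable set is the union of these sets over $n\in\mathbb N$.
\end{proof}

\section{The approximate control of the hydrodynamic system}\label{sec-approx}

\begin{proof}[Proof of Theorem \ref{approx}]
We first fix $(\hbar,X^\ini,X^\fin)$. Call a control \emph{good} if the solution issued from $X^\ini$ exists on $[0,T]$ and satisfies $\|X(T)-X^\fin\|_m<\e$.

\step{1} \emph{There is a good control in $C^\infty([0,T];E_j)$ for some $j$.} Choose a positive function $\rho\in C^\infty([0,T];H^{m+5})$ of mean $1$ such that $\rho=\rho^\ini$ and $\pa_t\rho=-\dv(\rho^\ini\nabla S^\ini)$ at $t=0$, and likewise at $t=T$ with the final state. The elliptic equation $\dv(\rho\nabla S)=-\pa_t\rho$ defines $S\in C^\infty([0,T];H^{m+6})$, which has the right values at both ends. The second equation of \eqref{qhd} then defines $F\in C^\infty([0,T];H^{m+3})$. By Theorem \ref{stab}, the projection of $F$ on $E_j$ is good for large $j$.

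\step{2} \emph{From $E_{j+1}$ to $E_j$, for $j\ge1$.} Let $F\in C^\infty([0,T];E_{j+1})$ be good, and let $X\in C([0,T];\cX^{m+7})$ be its solution. If $|\xi|_\infty=j+1$, write $\xi=\xi'+\xi''$, where $\xi''$ is the vector of the signs of the coordinates of $\xi$. Then $|\xi'|_\infty=j$ and $\xi'\cdot\xi''>0$. For $a\in\mathbb C$,
\[
\bigl|\nabla\bigl(e^{\ii\xi'\cdot x}+\bar ae^{-\ii\xi''\cdot x}\bigr)\bigr|^2=|\xi'|^2+|a|^2|\xi''|^2-2\xi'\cdot\xi''\re(ae^{\ii\xi\cdot x}).
\]
Taking real and imaginary parts of such functions, with $a=a(t)$, we can write
\[
F=F_0+\frac14\sum_{l=1}^{l_0}|\nabla\varphi_l|^2,\qquad F_0,\varphi_l\in C^\infty([0,T];E_j).
\]
Define
\[
\varphi^n\eqdefa\sum_{l=1}^{l_0}\varphi_l\sin(2\pi lnt/T),\qquad X^n\eqdefa X+(0,\varphi^n),\qquad F^n\eqdefa F_0-\pa_t\varphi^n .
\]
Then $X^n=X$ at $t=0$ and at $t=T$, and $\pa_tX^n=\cG(X^n)-(0,F^n)+e^n$ with
\[
e^n=\Bigl(\dv(\rho\nabla\varphi^n),\ \nabla S\cdot\nabla\varphi^n+\frac12|\nabla\varphi^n|^2-\frac14\sum_l|\nabla\varphi_l|^2\Bigr).
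\]
This is a finite sum of terms $h(t)e^{2\ii\pi qnt/T}$, where $q\ne0$ and $h\in C([0,T];\cX^{m+2})$ do not depend on $n$. By the Riemann--Lebesgue lemma, $\mathcal K^n(t)\eqdefa\int_0^te^n\,dt'$ tends to $0$ in $C([0,T];\cX^{m+2})$. The functions $X^n-\mathcal K^n$ are bounded in that space. They solve \eqref{sys} with the control $F^n$ up to the residual $\cG(X^n)-\cG(X^n-\mathcal K^n)$, which tends to $0$ in $C([0,T];\cX^m)$. The constants of Theorem \ref{stab} do not depend on the control, so $F^n$ is good for large $n$.

\step{3} \emph{Uniformity.} Steps 1 and 2 give a good control in $C^\infty([0,T];E_1)$. By Theorem \ref{stab} it remains good after a cut-off near $t=0$ and $t=T$. Its solution solves the system with another parameter $\hbar'$ up to a residual $O(|\hbar-\hbar'|)$. By Theorem \ref{stab} again, the same control is good, with uniform bounds on the solution, for all triples in a neighbourhood of $(\hbar,X^\ini,X^\fin)$ in $[0,1]\times(H^{m+7})^4$. The set of triples under consideration is compact in this space, so finitely many controls suffice.
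\end{proof}

\section{The exact control to the constant state}\label{sec-exact}

In this section we prove Theorem \ref{local}. The $n$-th stage of the construction lasts $2^{-n}$. It takes the state from a very small neighbourhood of a state $Y_n$ to a much smaller neighbourhood of $Y_{n+1}$, and $Y_n\to0$. Here is the plan.
\begin{itemize}
\item[1)] In Section \ref{sec-pot} we define the potentials. Consecutive stages use different potentials, so that the profiles stored for later stages are too small to matter.
\item[2)] In Section \ref{sec-series} we replace the end-point map of a stage by a Taylor polynomial of high but fixed degree.
\item[3)] In Section \ref{sec-nonres} we choose time frequencies which avoid all resonances up to that degree. The final state then has essentially only low frequencies.
\item[4)] In Section \ref{sec-quad} we show that the quadratic interaction between a fixed control and a smaller, adjustable one produces any low-frequency correction.
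\item[5)] In Section \ref{sec-step} we carry out one stage, and in Section \ref{sec-end} we chain the stages by means of Theorem \ref{reg}.
\end{itemize}

\subsection{Construction of the control potentials}\label{sec-pot}
Set
\begin{equation}\label{exponents}
K\eqdefa720(s+6)(d+1),\quad B\eqdefa2K,\quad p\eqdefa B^2,\quad \nu\eqdefa8p,\quad k\eqdefa s+2\nu+8 .
\end{equation}
For $n\ge1$ we define the following numbers, whose index $n$ is usually omitted:
\begin{gather*}
N\eqdefa2^{B^n},\qquad \tau\eqdefa2^{-n},\qquad J\eqdefa2\,\#\{\eta\in\Z^d;\ 0<|\eta|\le N\},\qquad L\eqdefa J^{28},\qquad \la\eqdefa J^{30},\\
\kappa\eqdefa\la^{-s-4},\qquad \Theta\eqdefa\la^{2s+12},\qquad b\eqdefa\Theta^{-4},\qquad \e\eqdefa b^3 .
\end{gather*}
Let $\phi$ run over the functions $\cos(\eta\cdot x)$ and $\sin(\eta\cdot x)$ with $0<|\eta|\le N$, keeping one vector in each pair $\pm\eta$. We list the $J$ functions $1\pm\phi$ as $\theta_j$, $J<j\le2J$, and we put
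\begin{equation}\label{defQ}
P_n\eqdefa\sum_{J<j\le2J}\theta_j(x)\cos(jLx_1),\qquad Q_0\eqdefa\sum_{n\ \rm even}\kappa_nP_n,\qquad Q_1\eqdefa\sum_{n\ \rm odd}\kappa_nP_n .
\end{equation}
Since $\|\kappa_nP_n\|_{H^{s+3}}\le C/\la_n$, both series converge in $H^{s+3}$.

From now on $n$ is larger than a number which depends only on $d$, $s$ and $g$. Constants do not depend on $n$, $\hbar$ or the states. A quantity is \emph{negligible} if it is $O(N^{-h})$ for every $h$, with constants of this kind. We have $N\le J\le N^{d+1}$, so $J,L,\la,\Theta$ and the inverses of $\kappa,b,\e$ are bounded by fixed powers of $N$. On the other hand, $1/\tau$ is smaller than any fixed positive power of $N$. Furthermore,
\begin{equation}\label{scales}
\e_n\ge N_n^{-K},\qquad \la_n^{20}\le N_{n+1},\qquad N_n^{-p}=N_{n+2}^{-1}\le\e_{n+1}^2 .
\end{equation}
The $n$-th stage uses the potential $Q\in\{Q_0,Q_1\}$ which contains $P_n$. Let $Q^{\rm old}$ be the sum of its terms of index less than $n$, and let $Q^\flat\eqdefa Q^{\rm old}+\kappa P_n$. The spectrum of $Q^{\rm old}$ lies in $\{|\xi|\le N^{1/20}\}$. The first omitted term has index $n+2$, and therefore
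\begin{equation}\label{tailQ}
\|Q-Q^\flat\|_{H^{s+3}}\le CN^{-p}.
\end{equation}

\subsection{Power series expansion}\label{sec-series}
On the Fourier mode $\xi\neq0$, the operator $\cL$ is the matrix
\[
\begin{pmatrix}0&|\xi|^2\\-\mu(\xi)&0\end{pmatrix},\qquad \mu(\xi)\eqdefa c^2+\frac{\hbar^2|\xi|^2}4 .
\]
Its eigenvalues are $\pm\ii\om(\xi)$, where $\om(\xi)\eqdefa|\xi|\sqrt{\mu(\xi)}$, and its spectral projectors have norm $O(|\xi|)$. We have $c|\xi|\le\om(\xi)\le C|\xi|^2$ and
\begin{equation}\label{disp}
\frac{|\xi'|}{|\xi|}\le\frac{\om(\xi')}{\om(\xi)}\le\frac{|\xi'|^2}{|\xi|^2}\qquad\hbox{for }0<|\xi|\le|\xi'| .
\end{equation}
Let $\Pi_M$ be the projection on the modes with $\om(\xi)\le M$, and let $\cZ_M$ be the space of real pairs in its range. For a function of $x$ or a pair $X$, we denote by $|X|$ the sum of the moduli of its Fourier coefficients. We always have $|X|\le C\|X\|_s$. Conversely, $\|X\|_m\le C\la^{m+1}|X|$ if the spectrum of $X$ lies in $\{|\xi|\le\la\}$. The Duhamel operator
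\[
\cD U(t)\eqdefa\int_0^te^{(t-t')\cL}U(t')\,dt',\qquad 0\le t\le\tau,
\]
has norm $O(|\xi|)$ on the mode $\xi$, for the supremum norm in time.

Let $\sum_{l\ge2}\cB_l(X,\dots,X)$ be the Taylor series of $\cB$. Each $\cB_l$ is a symmetric multilinear differential expression with bounded constant coefficients, and it contains at most two derivatives in total. In particular,
\begin{equation}\label{B2}
\begin{split}
2\cB_2(X,X')=-\Bigl(&\dv(r\nabla S'+r'\nabla S),\\
&\nabla S\cdot\nabla S'+g''(1)rr'+\frac{\hbar^2}4\bigl(r\Delta r'+r'\Delta r+\nabla r\cdot\nabla r'\bigr)\Bigr).
\end{split}
\end{equation}
For $X_0\in\cZ_{N^{3/4}}$ and $w\in C_c^\infty(0,\tau)$, define $U[w]\eqdefa\cD(0,-wQ^\flat)$ and
\begin{gather*}
X^{(1)}\eqdefa e^{t\cL}X_0+U[w],\qquad X^{(m)}\eqdefa\cD\sum_{l\ge2}\ \sum_{m_1+\dots+m_l=m}\cB_l\bigl(X^{(m_1)},\dots,X^{(m_l)}\bigr),\\
\widetilde X\eqdefa\sum_{m=1}^pX^{(m)},\qquad \cE(X_0,w)\eqdefa\widetilde X(\tau).
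\end{gather*}
Put $\mathbf e\eqdefa(1,0,\dots,0)$. All the frequencies of these functions have the form
\begin{equation}\label{cluster}
\xi=jL\mathbf e+\eta,\qquad |j|\le CJ,\qquad |\eta|\le CN,
\end{equation}
and so satisfy $|\xi|\le\la$. The term $X^{(m)}$ is a homogeneous polynomial of degree $m$ in $(X_0,w)$. Since $\cD$ costs a factor $C\la$ and $\cB_l$ a factor $C\la^2$, an induction gives
\begin{equation}\label{multi}
\sup_t|X^{(m)}|\le C\la^{4m-3}\bigl(|X_0|+\|w\|_{L^\infty}\bigr)^m,\qquad m\le p .
\end{equation}
By polarization, the same bound holds for the associated symmetric $m$-linear map.

\begin{lemma}\label{taylor}
If $|X_0|+\|w\|_{L^\infty}\le\Theta^{-3}$, then $\|\widetilde X(t)\|_{s+2}\le\Theta^{-1}$. Moreover $\widetilde X$ solves \eqref{sys}, with $F=wQ^\flat$ as well as with $F=wQ$, up to a residual $O(N^{-p})$ in $C([0,\tau];\cX^s)$.
\end{lemma}

\begin{proof}
By \eqref{multi} we have $\|X^{(m)}\|_{s+2}\le C\Theta^{-2m}$. For $F=wQ^\flat$, the terms of degree at most $p$ in the residual cancel by construction. Taylor's formula for $\cB:\cX^{s+2}\to\cX^s$ bounds the rest by $C\Theta^{-2p}$. For $F=wQ$ we use \eqref{tailQ} in addition.
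\end{proof}

\subsection{Non-resonant controls}\label{sec-nonres}
Write $\om_j\eqdefa\om(jL\mathbf e)$, $\om_*\eqdefa\om_J$ and $\mu_*\eqdefa\om_*^2/(JL)^2$. Note that $cJ^{29}\le\om_*\le CJ^{58}$.

\begin{lemma}\label{freq}
There is $\Omega\in[\om_*J^{-7},2\om_*J^{-7}]$ such that
\begin{equation}\label{nonres}
|q\Omega\pm\om(jL\mathbf e+\eta)|\ge\tfrac12\om_*J^{-10}\ge N^2
\end{equation}
for all $(q,j)\in\Z^2\setminus\{(0,0)\}$ with $|j|\le J^2$ and all $|\eta|\le J^2$.
\end{lemma}

\begin{proof}
Put $y=\om_*J^{-7}/\Omega\in[1/2,1]$. For $j\ge1$ we have $\om_j/\Omega=A_jy$, and $A_j\ge1$ by \eqref{disp}. The set of $y$ for which ${\rm dist}(A_jy,\Z)<J^{-3}$ therefore has measure at most $5J^{-3}$. The union of these sets over $1\le j\le J^2$ does not cover $[1/2,1]$. Hence we can choose $\Omega$ such that ${\rm dist}(\om_j,\Omega\Z)\ge\om_*J^{-10}$ for all these $j$. By \eqref{disp},
\begin{equation}\label{width}
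|\om(jL\mathbf e+\eta)-\om_j|\le C\om_j\frac{|\eta|}{|j|L}\le C\om_*J^{-24},
\end{equation}
which settles the case $j\ne0$. If $j=0$ and $q\neq0$, it suffices to note that $\om(\eta)\le CJ^4\le\Omega/2$.
\end{proof}

We fix such an $\Omega$. Let $1/\tau\le M\le N$. We use the following terminology.
\begin{itemize}
\item A function $v\in C^\infty([0,\tau])$ is \emph{$M$-slow} if $|v^{(i)}|\le C_iN^CM^i$ for all $i$, with an exponent $C$ independent of $i$.
\item It is \emph{transient} if it vanishes near $t=0$ and if $v^{(i)}(\tau)$ is negligible for every $i$.
\item An \emph{$M$-train} is a sum $\sum U_{q,\xi}(t)e^{\ii q\Omega t+\ii\xi\cdot x}$, taken over $|q|\le CJ^7$ and over the frequencies \eqref{cluster}. Its coefficients must be $M$-slow, and they must be transient unless $q=0$ and $\om(\xi)\le M$.
\item An \emph{$M$-control} is a real function $\sum_{0<|q|\le CJ^7}w_q(t)e^{\ii q\Omega t}$ with $M$-slow coefficients $w_q\in C_c^\infty(0,\tau)$.
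\end{itemize}
For $\varpi\in\R$, the function $\cR_\varpi v(t)\eqdefa\int_0^te^{-\ii\varpi t'}v(t-t')\,dt'$ is the solution of $y'+\ii\varpi y=v$, $y(0)=0$. On functions which vanish near $0$, the operator $\cR_\varpi$ commutes with $\pa_t$, and for $\varpi\ne0$ and every $I\ge1$
\begin{equation}\label{ipp}
\cR_\varpi v=\sum_{l<I}\frac{(-\pa_t)^lv}{(\ii\varpi)^{l+1}}+\frac{\cR_\varpi(-\pa_t)^Iv}{(\ii\varpi)^I}.
\end{equation}

\begin{lemma}\label{train}
Fix $\delta\in(0,1/8]$.
\begin{itemize}
\item[(i)] If $U$ is an $M$-train and $MN^\delta\le N$, then $\cD U$ is an $MN^\delta$-train. The terms of $U$ with $(q,j)\ne(0,0)$ make a negligible contribution to $\cD U(\tau)$.
\item[(ii)] Let $M\le N^{3/4}$, let $X_0\in\cZ_M$ with $|X_0|\le1$, and let $w$ be an $M$-control. Then $U[w](\tau)$ and $(1-\Pi_{MN^\delta})\cE(X_0,w)$ are negligible.
\end{itemize}
\end{lemma}

\begin{proof}
(i) We diagonalize $\cL$. Then $\cD$ replaces each component $v$ of $U_{q,\xi}$ by $\cR_\varpi v$, where $\varpi=q\Omega\pm\om(\xi)$. If $q=0$ and $\om(\xi)\le MN^\delta$, the differential equation shows by induction that $\cR_\varpi v$ is $MN^\delta$-slow.

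In all other cases $v$ is transient, and $|\varpi|\ge MN^\delta$ either directly or by \eqref{nonres}. Then $\cR_\varpi v$ is $M$-slow and vanishes near $0$. Apply \eqref{ipp} to $v^{(i)}$ at $t=\tau$. The sum is negligible, and the remainder is $O(N^{C+i-\delta I})$ with $I$ arbitrary. Hence $\cR_\varpi v$ is transient. These cases include all the terms with $(q,j)\ne(0,0)$, and there are only $O(N^C)$ terms.

(ii) The source $(0,-wQ^\flat)$ is an $M$-train in which every term has $q\ne0$. This gives the first assertion. Next, $e^{t\cL}X_0$ is an $M$-train, and space derivatives preserve $M$-trains. The product of two $M$-trains is a $4M$-train. Indeed, a transient function times a slow function is transient, and $\om(\xi+\xi')\le4\max(\om(\xi),\om(\xi'))$ by \eqref{disp}. The function $\widetilde X$ is built by a bounded number of these operations and of applications of $\cD$. Using (i) with a small enough fixed exponent, we see that $\widetilde X$ is an $MN^\delta$-train. It remains to evaluate it at $t=\tau$.
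\end{proof}

\subsection{Control through the quadratic term}\label{sec-quad}
Let $g_*\eqdefa g'(1)+g''(1)$ and $I\eqdefa3s+18$. For $J<j\le2J$, let $\Lambda_j$ be the multiple of $\Omega$ immediately above $\om_j$ if $g_*\ge0$, and the one immediately below $\om_j$ if $g_*<0$. By \eqref{disp},
\begin{equation}\label{gap}
\om_*\le\om_j\le4\om_*,\qquad \om_{j+1}-\om_j\ge\frac{\om_*}{2J}\qquad(J\le j\le2J).
\end{equation}
Hence the numbers $\Lambda_j$ and $\Omega,2\Omega,\dots,(2I+1)\Omega$ are distinct positive multiples of $\Omega$, all less than $5\om_*$. Let $\mathcal F$ be the set of these numbers. Fix $\chi\in C_c^\infty(0,1)$ equal to $1$ on $[1/3,2/3]$, and define the reference control
\[
w_*(t)\eqdefa\chi(t/\tau)\sum_{\Lambda\in\mathcal F}\cos(\Lambda t).
\]
It is a $\tau^{-1}$-control, and $\|w_*\|_{L^\infty}\le CJ$.

\begin{prop}\label{quad}
There is a linear map $\sigma:\cZ_{N^{3/4}}\to C_c^\infty(0,\tau)$ such that
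\begin{gather}
\|\pa_t^i\sigma[Z]\|_{L^\infty}\le C_i\Theta\la^{2i}|Z|\qquad(i\ge0),\label{sigma}\\
\bigl|2\cD\cB_2\bigl(U[w_*],U[\sigma[Z]]\bigr)(\tau)-Z\bigr|\le CN^{-2}|Z| .\label{inverse}
\end{gather}
Moreover, if $1/\tau\le M\le N^{3/4}$, $Z\in\cZ_M$ and $|Z|\le1$, then $\sigma[Z]$ is an $M$-control.
\end{prop}

\begin{proof}
By homogeneity we may assume that $|Z|=1$. We say that a function $a(t)$ has \emph{size} $\alpha$ if it vanishes near $0$ and $|a^{(i)}|\le C_i\alpha N^i$ for all $i$.

\step{1} \emph{A slow force which produces $Z$.} Let $Z\in\cZ_M$ and $(r^0,S^0)\eqdefa e^{(t-\tau)\cL}Z$. Let $\chi_1$ be a fixed smooth function of $t/\tau$, equal to $0$ for $t\le\tau/3$ and to $1$ for $t\ge2\tau/3$. A direct computation shows that
\[
\cD(0,f)=\bigl(\chi_1r^0,\ \chi_1S^0+\chi_1'(-\Delta)^{-1}r^0\bigr)\qquad\hbox{for}\quad f\eqdefa\chi_1''(-\Delta)^{-1}r^0+2\chi_1'S^0 .
\]
Thus $\cD(0,f)(\tau)=Z$. The explicit form of $e^{t\cL}$ gives $|\pa_t^i\Delta^{-1}r^0|+|\pa_t^iS^0|\le CM^i$. Since $4\phi=(1+\phi)^2-(1-\phi)^2$ and $\tau^{-2}\le N$, we can write
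\[
f=\sum_{J<j\le2J}f_j(t)\theta_j^2,\qquad |f_j^{(i)}|\le C_iNM^i .
\]
The functions $f_j$ are real, linear in $Z$ and supported in $[\tau/3,2\tau/3]$.

\step{2} \emph{Definition of $\sigma$.} For $\Lambda\in\mathcal F$ and $J<l\le2J$, set
\[
D(\Lambda,l)\eqdefa\frac{\Lambda^2-\om_l^2}{(lL)^2},\qquad \gamma(\Lambda,l)\eqdefa\frac1{D(\Lambda,l)}+\frac{g_*}{D(\Lambda,l)^2},
\]
and $D_j\eqdefa D(\Lambda_j,j)$, $\gamma_j\eqdefa\gamma(\Lambda_j,j)$. Our choice of $\Lambda_j$ ensures that $|\gamma_j|=|D_j|^{-1}+|g_*||D_j|^{-2}$. By \eqref{nonres} and \eqref{gap},
\[
|D(\Lambda,l)|\ge\frac{\mu_*}{CJ^{10}},\qquad |D_j|\le\frac{C\mu_*}{J^{7}},\qquad |D(\Lambda,l)|\ge\frac{\mu_*}{CJ}\quad\hbox{if }\Lambda\ne\Lambda_l .
\]
Consequently, for all $j$, $l$ and $\Lambda$,
\begin{equation}\label{select}
\frac{\mu_*}{D(\Lambda,l)^2}\le CJ^{10}|\gamma_j|,\qquad\hbox{and}\qquad|\gamma(\Lambda,l)|\le CJ^{-6}|\gamma_j|\quad\hbox{if }\Lambda\ne\Lambda_l .
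\end{equation}
Let $\beta_{jq}$, $1\le q\le2I+1$, be the values at $\Omega/\Lambda_j\in[0,1]$ of the Lagrange basis polynomials for the nodes $1/q$. They are bounded, and
\begin{equation}\label{lagrange}
\mathsf P(1/\Lambda_j)=\sum_q\beta_{jq}\mathsf P\bigl(1/(q\Omega)\bigr)\qquad\hbox{for every polynomial $\mathsf P$ of degree at most $2I$.}
\end{equation}
We define
\[
a_j\eqdefa-\frac{4f_j}{\kappa^2\gamma_j},\qquad \sigma[Z]\eqdefa\sum_{J<j\le2J}a_j(t)\Bigl(\cos(\Lambda_jt)-\sum_{q=1}^{2I+1}\beta_{jq}\cos(q\Omega t)\Bigr).
\]
The function $a_j$ has size $\alpha_j\eqdefa N/(\kappa^2|\gamma_j|)$. As $1/|\gamma_j|\le|D_j|\le\la^2$, we get $\sum_j\alpha_j\le\Theta$. Together with $5\om_*\le\la^2$, this proves \eqref{sigma}. The last assertion of the proposition follows from the bounds on $f_j$.

For a train $U$, let $\langle U\rangle$ be the sum of its terms with $(q,j)=(0,0)$. By Lemma \ref{train} (i), only this part of the quadratic term matters in \eqref{inverse}. On it, $\cD$ costs a factor $CN$. It is therefore enough to prove that
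\begin{equation}\label{goal}
\sup_t\bigl|\bigl\langle2\cB_2(U[w_*],U[\sigma[Z]])\bigr\rangle-(0,f)\bigr|\le CNJ^{-4}.
\end{equation}
Two different frequencies of $\mathcal F$ do not contribute to $\langle\cdot\rangle$. Hence the average in \eqref{goal} equals
\begin{equation}\label{sumPhi}
\sum_j\Bigl(\Phi(\Lambda_j,a_j)-\sum_q\beta_{jq}\Phi(q\Omega,a_j)\Bigr),
\end{equation}
where
\[
\Phi(\Lambda,a)\eqdefa\bigl\langle2\cB_2\bigl(U[\chi(t/\tau)\cos\Lambda t],U[a\cos\Lambda t]\bigr)\bigr\rangle .
\]
Likewise, two different pieces of $Q^\flat=Q^{\rm old}+\kappa\sum_l\theta_l\cos(lLx_1)$ do not contribute. Thus $\Phi=\Phi^{\rm old}+\kappa^2\sum_l\Phi^l$, where $\Phi^{\rm old}$ and $\Phi^l$ are obtained by replacing $Q^\flat$ with $Q^{\rm old}$ and with $\theta_l\cos(lLx_1)$ respectively.

\step{3} \emph{The terms $\Phi^l$.} Let $a$ have size $\alpha$ and be supported in $[\tau/3,2\tau/3]$, and write $D=D(\Lambda,l)$. The function $\theta_l\cos(lLx_1)$ has at most six Fourier modes $\xi$, all within distance $N$ of $\pm lL\mathbf e$. The linear response to the potential $ae^{\ii\Lambda t+\ii\xi\cdot x}$ satisfies $\pa_t^2r+\om(\xi)^2r=-|\xi|^2ae^{\ii\Lambda t+\ii\xi\cdot x}$ and $S=|\xi|^{-2}\pa_tr$. Therefore
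\[
(r,S)=\bigl(v,\ |\xi|^{-2}(\ii\Lambda v+v')\bigr)e^{\ii\Lambda t+\ii\xi\cdot x},\qquad v=-|\xi|^2\cR_{\Lambda-\om(\xi)}\cR_{\Lambda+\om(\xi)}a .
\]
Let $\varpi=\Lambda\pm\om(\xi)$. By \eqref{nonres}, and by \eqref{ipp} with three terms in the sum, $\ii\varpi\cR_\varpi a-a$ has size $\alpha N/|\varpi|\le C\alpha J^{-18}$. By the first inequality in \eqref{width}, $|\om(\xi)-\om_l|\le C\om_*/L\le CJ^{-18}|\Lambda-\om_l|$. It follows that $Dv-a$ has size $\alpha J^{-18}$. The response to $a\cos(\Lambda t)\theta_l\cos(lLx_1)$ is thus
\begin{equation}\label{response}
\frac aD\,\theta_l\cos(lLx_1)\Bigl(\cos\Lambda t,\ -\frac{\Lambda}{(lL)^2}\sin\Lambda t\Bigr),
\end{equation}
up to errors whose coefficients are $O(J^{-18}\alpha/|D|)$ in the first component and $O(J^{-18}\alpha\sqrt{\mu_*}/(JL|D|))$ in the second one. The same holds with $\chi(t/\tau)$ in place of $a$ and with $\alpha=1$. Note that $\chi(t/\tau)a=a$.

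We insert these expressions in \eqref{B2}. Each product in the second component is $O(\mu_*\alpha/D^2)$, and derivatives falling on $\theta_l$ make a relative error $O(1/L)$. Averaging in $\Lambda t$ and in $lLx_1$ gives the main term
\[
-\frac{a\theta_l^2}{4D^2}\Bigl(\frac{\Lambda^2}{(lL)^2}+g''(1)-\frac{\hbar^2(lL)^2}4\Bigr)=-\frac{a\theta_l^2}{4D^2}(D+g_*).
\]
In the first component, the products under the divergence are $O(\sqrt{\mu_*}\alpha/D^2)$. Their main terms contain the factor $\cos\Lambda t\sin\Lambda t$ and so have zero average. After averaging, the divergence costs a factor $CN$. Altogether,
\[
\Phi^l(\Lambda,a)=\Bigl(0,-\frac14\gamma(\Lambda,l)\,a\,\theta_l^2\Bigr)+O\bigl(J^{-17}\mu_*D^{-2}\alpha\bigr).
\]
Now take $a=a_j$, and recall that $\kappa^2|\gamma_j|\alpha_j=N$. By \eqref{select},
\[
\kappa^2\Phi^j(\Lambda_j,a_j)=(0,f_j\theta_j^2)+O(NJ^{-7}),\qquad \kappa^2\Phi^l(\Lambda,a_j)=O(NJ^{-6})\quad\hbox{if }\Lambda\ne\Lambda_l .
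\]
The sum \eqref{sumPhi} contains $O(J^2)$ such terms. Their total is $(0,f)+O(NJ^{-4})$.

\step{4} \emph{The term $\Phi^{\rm old}$.} This term does not carry the small factor $\kappa^2$, and it is the reason for the weights $\beta_{jq}$. On the spectrum of $Q^{\rm old}$, both $\cL$ and $\cB_2$ have norm at most $N$. Let $a$ have size $\alpha$ and put $h=(0,-aQ^{\rm old})$. Then $\cD(e^{\pm\ii\Lambda t}h)=e^{\pm\ii\Lambda t}W$, where $(\pa_t\pm\ii\Lambda-\cL)W=h$. Hence
\[
W=\sum_{i<I}\frac{(\cL-\pa_t)^ih}{(\pm\ii\Lambda)^{i+1}}+\frac{(\cL-\pa_t)^IW}{(\pm\ii\Lambda)^I}.
\]
The sum is $O(\alpha)$. The function $(\cL-\pa_t)^IW$ solves the same equation as $W$, with the source $(\cL-\pa_t)^Ih$ and zero initial value. Since $\Lambda\ge\Omega\ge cJ^{22}$, the remainder is $O(NJ^{-21I}\alpha)$.

It follows that $\Phi^{\rm old}(\Lambda,a)$ is a polynomial of degree at most $2I$ in $1/\Lambda$, with coefficients independent of $\Lambda$, up to an error $O(N^2J^{-21I}\alpha)$. By \eqref{lagrange} the polynomials cancel in \eqref{sumPhi}. What is left is $O(N^2J^{-21I}\Theta)$, which is $O(J^{-4})$ because $\Theta=J^{60s+360}$ and $21I=63s+378$. This proves \eqref{goal}.
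\end{proof}

\subsection{One stage of the iteration}\label{sec-step}
The control $bw_*$ produces a drift of order $b^2$. We compensate for it in advance through the choice of $Y_n$. The function $\check w_*(t)\eqdefa w_*(\tau-t)$ is also a $\tau^{-1}$-control, and we set
\[
Y_n\eqdefa\Pi_{N^{1/k}}\overline{\cE(0,b\check w_*)} .
\]
The linear term of $\cE(0,b\check w_*)$ is negligible by Lemma \ref{train} (ii). Hence \eqref{multi} gives
\begin{equation}\label{sizeY}
|Y_n|\le\Theta b^2=\Theta^{-7},\qquad \|Y_n\|_{H^k\times H^k}\le CN\Theta^{-7}.
\end{equation}
By reversibility, Lemma \ref{taylor} and Theorem \ref{stab}, system \eqref{sys} with $F=bw_*Q^\flat$ has a solution $X^\sharp$ on $[0,\tau]$ with $X^\sharp(\tau)=0$, and $\|X^\sharp(0)-\overline{\cE(0,b\check w_*)}\|_s\le CN^{-p}$. Lemma \ref{train} (ii), with $M=1/\tau$ and $\delta=1/(2k)$, then shows that
\begin{equation}\label{sharp}
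\|X^\sharp(0)-Y_n\|_s\le\e_n .
\end{equation}

\begin{prop}\label{stage}
Let $n$ be large, and assume that
\begin{equation}\label{hyp}
\|X^\ini-Y_n\|_s\le\e_n,\qquad \|X^\ini\|_{s+\nu}\le N_n^{\nu/8}.
\end{equation}
Then there is $w\in C_c^\infty(0,\tau_n)$ with
\begin{equation}\label{sizew}
\|w^{(i)}\|_{L^\infty}\le C_i\Theta_n^{-3}\la_n^{2i}\qquad(i\ge0)
\end{equation}
such that the solution of \eqref{sys} with $F=wQ$ and $X(0)=X^\ini$ satisfies $\|X(\tau_n)-Y_{n+1}\|_s\le\e_{n+1}$.
\end{prop}

\begin{proof}
Let $X_0\eqdefa\Pi_{\sqrt N}X^\ini$. The discarded modes satisfy $|\xi|\ge N^{1/4}/C$, so \eqref{hyp} gives
\begin{equation}\label{tailX}
\|X^\ini-X_0\|_s\le CN^{-\nu/8}=CN^{-p}.
\end{equation}
Since $k\ge2B$, both $Y_n$ and $Y_{n+1}$ belong to $\cZ_{\sqrt N}$. By \eqref{scales}, \eqref{sizeY} and \eqref{hyp},
\[
\|X_0-Y_n\|_s\le\e,\qquad |X_0|\le2\Theta b^2,\qquad |Y_{n+1}|\le\e .
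\]
For $Z\in\cZ_{N^{3/4}}$ with $|Z|\le N\e$, define
\[
w[Z]\eqdefa bw_*+b^{-1}\sigma[Z],\qquad \Psi(Z)\eqdefa\cE(X_0,w[Z]).
\]
By \eqref{sigma}, $\|b^{-1}\sigma[Z]\|_{L^\infty}\le CN\Theta b^2$. Thus $|X_0|+\|w[Z]\|_{L^\infty}\le CJb\le\Theta^{-3}$, and $w[Z]$ satisfies \eqref{sizew}.

\step{1} \emph{The map $\Psi$ is close to a translation.} We claim that
\begin{equation}\label{Psi}
|\Psi(0)|\le C\e,\qquad |\Psi(Z')-\Psi(Z)-(Z'-Z)|\le N^{-1}|Z'-Z| .
\end{equation}
For the first bound, we compare $X^\sharp$ with the function $\widetilde X$ built from $(X_0,bw_*)$, using \eqref{sharp}, Lemma \ref{taylor} and Theorem \ref{stab}.

For the second one, we expand the difference by multilinearity and use \eqref{multi} and \eqref{sigma}. There are four kinds of terms.
\begin{itemize}
\item The linear term is $b^{-1}U[\sigma[Z'-Z]](\tau)$. It is a negligible multiple of $|Z'-Z|$, by Lemma \ref{train} (ii).
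\item The quadratic term which pairs $bw_*$ with $b^{-1}\sigma[Z'-Z]$ equals $Z'-Z+O(N^{-2}|Z'-Z|)$, by \eqref{inverse}.
\item The other quadratic terms are at most $C\la^8(N\Theta b^2)\,\Theta b^{-1}|Z'-Z|\le C\Theta^{-1}|Z'-Z|$.
\item The terms of degree at least three are at most $C\la^{12}(Jb)^2\,\Theta b^{-1}|Z'-Z|\le C\Theta^{-1}|Z'-Z|$.
\end{itemize}
This proves \eqref{Psi}.

\step{2} \emph{A finite iteration.} Let $M_i\eqdefa N^{1/2+i/(4p)}$ for $0\le i\le p$. Starting from $Z_0=0$, define
\[
\Xi_i\eqdefa Y_{n+1}-\Psi(Z_i),\qquad Z_{i+1}\eqdefa Z_i+\Pi_{M_{i+1}}\Xi_i\quad(i<p).
\]
We check by induction that $Z_i\in\cZ_{M_i}$, $|Z_i|\le C\e$ and $|\Xi_i|\le CN^{-i}\e$. For $i=0$ this follows from \eqref{Psi}. If it holds for some $i<p$, then $Z_{i+1}\in\cZ_{M_{i+1}}$ and $|Z_{i+1}|\le C\e\le N\e$, and \eqref{Psi} gives
\[
|\Xi_{i+1}|\le|(1-\Pi_{M_{i+1}})\Psi(Z_i)|+N^{-1}|\Xi_i| .
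\]
Since $w[Z_i]$ is an $M_i$-control, the first term is negligible by Lemma \ref{train} (ii) with $\delta=1/(4p)$. This completes the induction. In particular,
\[
\|Y_{n+1}-\Psi(Z_p)\|_s\le C\la^{s+1}\e N^{-p}\le N^{-p}.
\]

\step{3} \emph{Back to the true solution.} Take $w=w[Z_p]$. By Lemma \ref{taylor}, \eqref{tailX} and Theorem \ref{stab}, the solution issued from $X^\ini$ with $F=wQ$ exists on $[0,\tau]$ and satisfies $\|X(\tau)-\Psi(Z_p)\|_s\le CN^{-p}$. In view of \eqref{scales}, we conclude that $\|X(\tau)-Y_{n+1}\|_s\le C\e_{n+1}^2\le\e_{n+1}$.
\end{proof}

\subsection{Proof of Theorem \ref{local}}\label{sec-end}
Let $\delta$ be given by Theorem \ref{reg} for the integer $\nu$ of \eqref{exponents}. Let $n_0$ be a large integer, independent of $\hbar$, and put
\[
t_{n_0}\eqdefa0,\qquad t_{n+1}\eqdefa t_n+\tau_n,\qquad t_\infty\eqdefa2^{1-n_0}<\min(T,1).
\]
We take $Y=Y_{n_0}$ and $\e=\e_{n_0}$. By \eqref{sizeY}, $Y$ satisfies the required bounds. Let $\|X^\ini-Y\|_{k-8}\le\e_{n_0}$. Since $k-8=s+2\nu$, we have $\|X^\ini\|_{s+2\nu}\le\min(\delta,1)$, and \eqref{hyp} holds for $n=n_0$.

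Suppose that the control has been built on $[0,t_n]$ by Proposition \ref{stage}, and that $X(t_n)$ satisfies \eqref{hyp}. We apply the proposition on $[t_n,t_{n+1}]$, which gives the first inequality of \eqref{hyp} for $n+1$. On each interval $[t_l,t_{l+1}]$ with $n_0\le l\le n$, and for $j\le\nu$, \eqref{sizew} gives
\[
\|\pa_t^jF\|_{H^{s+1}}\le C\Theta_l^{-3}\la_l^{2j}\le\delta(\la_n^2)^{(j-1)_+}.
\]
Theorem \ref{reg} therefore applies on the whole interval $[0,t_{n+1}]$, with $\Lambda=\la_n^2$. By \eqref{scales},
\[
\|X(t_{n+1})\|_{s+\nu}\le C\la_n^{2\nu}\le CN_{n+1}^{\nu/10}\le N_{n+1}^{\nu/8},
\]
which is the second inequality of \eqref{hyp} for $n+1$. The construction thus continues for all $n\ge n_0$.

We obtain a control $F=w_0Q_0+w_1Q_1$ on $[0,t_\infty)$, which we extend by zero to $[0,T]$. By \eqref{sizew}, the $C^s$ norms of $w_0$ and $w_1$ on $[t_n,t_{n+1}]$ are $O(\Theta_n^{-2})$. Hence $w_0,w_1\in C^s([0,T])$, they are compactly supported in $(0,T)$, and their norms tend to $0$ as $n_0\to\infty$. By Theorem \ref{stab} with $\widetilde X=0$, the solution exists on $[0,T]$ and satisfies $\|X(t)\|_s\le1$ and $\rho\ge1/2$. It is continuous in $\cX^s$, so
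\[
X(t_\infty)=\lim_{n\to\infty}X(t_n)=\lim_{n\to\infty}Y_n=0 .
\]
Since $F=0$ afterwards, $X(T)=0$. This proves Theorem \ref{local}, and with it Theorem \ref{main}. \qed

\end{document}
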